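\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\III}{\mathrm{III}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf{e}}

\begin{document}

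\title{Prescribing the type of a Poisson boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a countable group which has a nontrivial Poisson boundary has, for every $\lambda\in[0,1]$, a symmetric random walk whose Poisson boundary is of type $\III_\lambda$. This answers a question of Bowen and Nevo. More generally, the Krieger flow can be any rigid ergodic flow, whereas some flows never occur for free groups. The main tool is a perturbation theorem for actions generating an amenable equivalence relation of type $\III$. We also construct a nondegenerate random walk of finite entropy, on a metabelian group, whose Poisson boundary is of type $\III_0$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

\subsection{The Poisson boundaries of a given group}

Let $G$ be a countable group and let $\mu\in\Prob(G)$ be \emph{nondegenerate}, i.e.\ its support generates $G$ as a semigroup. The action of $G$ on the Poisson boundary $(B,\nu)$ of $\mu$ is ergodic and amenable, and it is of type $\III$ unless $B$ is a point (see \cite{INO08,AB26}). By \cite{Kr76,CFW81}, its orbit equivalence relation is therefore determined by the Krieger flow. This flow is trivial in type $\III_1$, periodic in type $\III_\lambda$ for $0<\lambda<1$, and properly ergodic in type $\III_0$.

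The type has mostly been computed in geometric situations. For instance, Izumi--Neshveyev--Okayasu \cite{INO08} determined it for finitely supported measures on hyperbolic groups, and found that it is never $\III_0$. For general groups, Frisch--Hartman--Tamuz--Vahidi Ferdowsi \cite{FHTV19} showed that $G$ has a nontrivial Poisson boundary exactly when it has an infinite quotient with infinite conjugacy classes (ICC). Otherwise $G$ is called \emph{Choquet--Deny}. Erschler--Kaimanovich \cite{EK23} then produced a free Poisson boundary for every ICC group. Neither result addresses the type. The following question was raised by Bowen--Nevo \cite{BN13} in their work on pointwise ergodic theorems. It only has content when $G$ is not Choquet--Deny.

\begin{question*}
Given $G$, can one choose $\mu$ so that the Poisson boundary is of type $\III_\lambda$ for some $\lambda\in(0,1]$?
\end{question*}

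The possible values of $\lambda$, including $\lambda=0$, are also the subject of \cite[Problem 5.2]{AB26}. There, Avraham-Re'em--Bj\"orklund derive stationary actions of all types $\III_\lambda$ from one of type $\III_1$, and ask what happens for Poisson boundaries.

We show that on every group the type can be chosen at will. Call a nonsingular flow $\theta:\R^*_+\curvearrowright Z$ \emph{rigid} if there are $\lambda_n\to\infty$ such that $\theta_{\lambda_n}\to\mathrm{id}$. Trivial flows, periodic flows and translation flows on compact groups are rigid.

\begin{letterthm}\label{main}
Let $G$ be a countable group which is not Choquet--Deny and let $\theta$ be a rigid ergodic flow. There is a symmetric $\mu\in\Prob(G)$ of full support whose Poisson boundary has Krieger flow $\theta$. In particular, every type $\III_\lambda$ with $\lambda\in[0,1]$ occurs for $G$. If $G$ is ICC, the boundary action can be taken free.
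\end{letterthm}

The crossed product $\rL^\infty(B)\rtimes G$ is a noncommutative Poisson boundary of $\rL(G)$ \cite{Iz04,DP22}. Thus every ICC group factor has among its Poisson boundaries all the injective factors with separable predual and rigid flow of weights. These include the Powers factors and the injective factor of type $\III_1$.

The proof goes through a symmetric form of Jaworski's strong approximate transitivity \cite{Ja94}. We call a nonsingular action $G\curvearrowright(X,\nu)$ on a probability space \emph{two-sided SAT} if for all nonnull sets $A_+,A_-$ and all $\eps>0$, there is $g\in G$ with
$$(g\nu)(A_+)>1-\eps\quad\text{and}\quad(g^{-1}\nu)(A_-)>1-\eps.$$
We fix the equivalence relation first, which fixes the flow. We then perturb the action that generates it, and the random walk is chosen last.

\begin{letterthm}\label{perturbation}
Let $G$ be a countably infinite ICC group and let $\cR$ be an amenable ergodic equivalence relation with rigid Krieger flow. Then $\cR$ is generated by free actions of $G$, and a generic such action is two-sided SAT.
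\end{letterthm}

The idea behind Theorem \ref{perturbation} comes from the work of Houdayer--Marrakchi \cite{HM26} on almost periodic flows. They perturb a cocycle on an amenable relation so that it takes values in a countable dense subgroup and has an ergodic kernel. To do so, they build a model with these properties, adjust its invariants by the adjoint flows of Vaes--Verjans \cite{VV22}, and transport it by a classification theorem. We apply this to the Radon--Nikodym cocycle: we write $\cR$ as a skew product over a relation whose cocycle is rational and has an ergodic kernel. In this model a rigidity time can be taken to be an integer $D$, and $\cR$ then almost absorbs the set of short words in an alphabet of $D$ letters. Such words can be embedded in $G$ by means of the switching elements of \cite{FHTV19,EK23}.

\subsection{Random walks of finite entropy}

The proof of Theorem \ref{main} gives no control on the entropy $H(\mu)=-\sum_g\mu(g)\log\mu(g)$. In view of \cite{INO08}, one might expect that finite entropy, the standard hypothesis of boundary theory, rules out type $\III_0$. It does not.

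\begin{letterthm}\label{entropy}
There are a countable metabelian group $G$ and a nondegenerate $\mu\in\Prob(G)$ with $H(\mu)<\infty$ whose Poisson boundary is of type $\III_0$. Its Krieger flow is the suspension of the dyadic odometer under the constant ceiling $\log 2$.
\end{letterthm}

Here too we build a model first. Its Radon--Nikodym cocycle is a limit of coboundary perturbations of a homomorphism $G\to2^\Z$. The group is not finitely generated and $\mu$ is not symmetric. We do not decide whether a finitely supported measure can give type $\III_0$.

\subsection{An obstruction for free groups}

Some hypothesis on $\theta$ is needed in Theorem \ref{main}, although we do not know whether rigidity is the optimal one.

\begin{letterthm}\label{free}
There is an amenable ergodic equivalence relation of type $\III$ whose Krieger flow does not occur for the Poisson boundary of any nondegenerate measure on a free group of finite rank at least two.
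\end{letterthm}

\section{Preliminaries}

Measure spaces are standard and null sets are neglected. We view $\rL^1(X)$ as the space of absolutely continuous signed measures, with the total variation norm, and write $\cP(X)$ for its probability measures. Convergence of nonsingular transformations means pointwise norm convergence on $\rL^1(X)$. For $a\in\ell^1(G)$ and $\xi\in\rL^1(X)$, put $a*\xi=\sum_ga(g)\,g\xi$ and $\check a(g)=a(g^{-1})$.

\subsection{Poisson boundaries}

Let $\mu\in\Prob(G)$ be nondegenerate. A $G$-space $(X,\nu)$ with $\mu*\nu=\nu$ is the Poisson boundary of $\mu$ if and only if the Poisson transform, which sends $F$ to $g\mapsto\int F\,\rd(g\nu)$, is an isometry of $\rL^\infty(X,\nu)$ onto the space of bounded $\mu$-harmonic functions. We also use the following form of Kaimanovich's conditional entropy criterion. Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_n=g_1\cdots g_n$.

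\begin{theorem}[{\cite[Section 4]{Ka00}}]\label{criterion}
Assume that $H(\mu)<\infty$. Let $x=x(g_1,g_2,\dots)$ be a random point of a Borel $G$-space $X$ such that $x(g_1,g_2,\dots)=g_1x(g_2,g_3,\dots)$, and let $\nu$ be its law. Suppose that for every $\eps>0$ there are sets $A_n(x)\subset G$, depending measurably on $x$, such that $|A_n(x)|\le\exp(\eps n)$ and $\mathbb P(w_n\in A_n(x))\ge1/2$ for all large $n$. Then $(X,\nu)$ is the Poisson boundary of $\mu$.
\end{theorem}

\subsection{Equivalence relations and the SAT property}

An amenable relation is an increasing union of finite subrelations, and is generated by an action of $\bigoplus_\N\Z/2\Z$ \cite{CFW81}. An ergodic relation is of type $\III$ when its Krieger flow is not the translation flow on $\R^*_+$. This is the case if the flow is rigid. In type $\III$, any nonnull set is carried onto any other by a partial isomorphism of the relation. Two amenable ergodic relations of type $\III$ are isomorphic if and only if their Krieger flows are \cite{Kr76,CFW81}.

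The full group $[\cR]$ of a relation on a probability space $(X,\nu)$ is a Polish group for the topology defined by the distance $\nu\{x\mid ux\ne vx\}$. It acts continuously on $\rL^1(X)$.

\begin{lemma}\label{convex}
For a nonsingular action $G\curvearrowright(X,\nu)$, the following are equivalent:
\begin{enumerate}
\item The action is two-sided SAT.
\item For all $\xi_\pm\in\cP(X)$, the pairs $(\kappa*\xi_+,\check\kappa*\xi_-)$ with $\kappa\in\Prob(G)$ are dense in $\cP(X)\times\cP(X)$.
\item The conclusion of $(2)$ holds for $\xi_+=\xi_-=\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume (1). Since $\xi_\pm\ll\nu$, for all real $F_\pm\in\rL^\infty(X)$ we have
$$\sup_g\Big(\int F_+\,\rd(g\xi_+)+\int F_-\,\rd(g^{-1}\xi_-)\Big)=\operatorname{ess\,sup}F_++\operatorname{ess\,sup}F_-.$$
The Hahn--Banach theorem gives (2), which implies (3). Assume (3) and approximate the normalized restrictions of $\nu$ to $A_\pm$. Then the $\kappa$-average of $(g\nu)(A_+)+(g^{-1}\nu)(A_-)$ exceeds $2-\eps$, and (1) follows.
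\end{proof}

\begin{lemma}\label{locally finite}
If $\cR$ is amenable, ergodic and of type $\III$, then $[\cR]$ contains a countable locally finite subgroup whose action is two-sided SAT.
\end{lemma}
\begin{proof}
Let $H=\bigoplus_\N\Z/2\Z$ generate $\cR$, and let $\mathcal B$ be a countable $H$-invariant Boolean algebra generating the Borel sets. For $h\in H$ and an $h$-invariant set $E$, let $h_E$ be equal to $h$ on $E$ and to the identity elsewhere. Let $K_\infty$ be the group generated by the $h_E$ with $E\in\mathcal B$. Finitely many generators involve only a finite subgroup $H_0<H$ and a finite $H_0$-invariant subalgebra of $\mathcal B$. Their products act on each atom by elements of $H_0$, so $K_\infty$ is locally finite.

The closure of $K_\infty$ contains every $h_E$. It thus contains every involution $u\in[\cR]$, because the sets $\{x\mid ux=hx\}$ are $u$-invariant and cover $X$. Given $A_\pm$ and $\eps$, shrink the two sets so that they are disjoint and the complement $C$ of their union has $\nu(C)>1-\eps$. Let $u_\pm\in[\cR]$ be an involution which exchanges $C$ with $A_\pm$ and fixes the other points. Then $u=u_-u_+$ satisfies $u^{\pm1}C=A_\pm$. Any $g\in K_\infty$ close enough to $u$ has the required property.
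\end{proof}

\section{Adjoint flows and the rational model}

For an ergodic flow $\theta$, let $\rho=\theta^{(-1)}:\R^*_+\curvearrowright Y$ be the flow defined in \cite[Section 3.2]{HM26}, a variant of the adjoint flow of \cite{VV22}. By construction, $\rho$ is the restriction of the Maharam extension of $\theta$ to an invariant von Neumann subalgebra. Taking Maharam extensions is continuous, so $\rho$ is rigid whenever $\theta$ is. We need the following computation, which is the case of a trivial group in the proof of \cite[Theorem 5.4]{HM26}.

\begin{theorem}[\cite{VV22,HM26}]\label{model}
Let $\cT$ be an amenable ergodic relation of type $\III_1$ on $T$, with Radon--Nikodym cocycle $\delta$. The relation $\cT_{\rho,\delta}$ on $T\times Y$ given by
$$(t,y)\sim(t',\rho_{\delta(t',t)}y),\qquad(t',t)\in\cT,$$
is amenable and ergodic, and its Krieger flow is $\theta$.
\end{theorem}

Let $(I_j,p_j)_{j\ge1}$ list all finite probability spaces with positive rational weights, each one infinitely often. From now on, $\cT$ is the tail relation on $T=\prod_j(I_j,p_j)$. Its cocycle $\delta(t',t)=\prod_jp_j(t'_j)/p_j(t_j)$ has range $\Q^*_+$. Its kernel contains the finite permutations of identical factors, and so is ergodic by the Hewitt--Savage law. Hence $\cT$ is of type $\III_1$. By Krieger's theorem, every amenable ergodic relation of type $\III$ is isomorphic to some $\cT_{\rho,\delta}$.

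\begin{proposition}\label{absorption}
Let $\cR$ be an amenable ergodic relation on $X$ with rigid Krieger flow. Let $\Xi\subset\rL^1(X)$ be finite, let $L,c\ge1$ be integers and let $\eps>0$. There are arbitrarily large multiples $D$ of $c$ with the following property.

For every finite probability space $(I,p)$ such that $Lp(i)\in\{1,D^{-1},\dots,D^{-L}\}$ for all $i$, there is an isomorphism $\Theta:X\to X\times I$ of $\cR$ onto $\cR\times I^2$ such that $\|\Theta\xi-\xi\otimes p\|<\eps$ for all $\xi\in\Xi$.
\end{proposition}
\begin{proof}
We may assume that $\cR=\cT_{\rho,\delta}$. By approximation, we may also assume that the densities of the $\xi\in\Xi$ depend only on $y$ and on $t_1,\dots,t_J$. Let $\rho$ act on $T\times Y$ through the second coordinate. If $\lambda_n\to\infty$ and $\rho_{\lambda_n}\to\mathrm{id}$, then $D_n=c\lceil\lambda_n/c\rceil$ satisfies $D_n/\lambda_n\to1$, and so $\rho_{D_n}\to\mathrm{id}$. Take $D=D_n$ such that $\|\rho_D\xi-\xi\|<\eps/L$ for $\xi\in\Xi$.

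Choose $j>J$ with $(I_j,p_j)=(I,p)$. Let $\hat t\in T$ be obtained from $t$ by deleting $t_j$ and moving back by one step the later coordinates which lie in copies of $(I,p)$. Then $t\mapsto(\hat t,t_j)$ is a measure preserving isomorphism of $\cT$ onto $\cT\times I^2$, and $\delta(t',t)=\delta(\hat t',\hat t)\,p(t'_j)/p(t_j)$. It follows that
$$\Theta(t,y)=\big(\hat t,\rho_{1/(Lp(t_j))}y,t_j\big)$$
is an isomorphism of $\cR$ onto $\cR\times I^2$. For $\xi\in\Xi$, we have $\Theta\xi=\sum_ip(i)\,\rho_{1/(Lp(i))}\xi\otimes\delta_i$. It remains to note that $\|\rho_{D^n}\xi-\xi\|<\eps$ for $0\le n\le L$.
\end{proof}

\begin{lemma}\label{nonempty}
Every amenable ergodic relation of type $\III$ is generated by a free action of any given countably infinite group $G$.
\end{lemma}
\begin{proof}
Inductively, realize the $I_j$ as subsets of $G$ so that all the product maps $I_1\times\dots\times I_n\to G$ are injective. Then $c(t,t')=t_1\cdots t_n(t'_1\cdots t'_n)^{-1}$, for $n$ large, is a cocycle on $\cT$ with trivial kernel. Let $B$ be the quotient of $G\times T$ by $(g,t)\sim(gc(t,t'),t')$. Each $\{g\}\times T$ injects into $B$, so $B$ is standard. The left action of $G$ on $B$ is free. The set $\{e\}\times T$ meets every orbit, and the orbit relation restricts to $\cT$ on it. This orbit relation is thus isomorphic to $\cT$. So $\cT$ is generated by a free action of $G$, and $g(t,y)=(gt,\rho_{\delta(gt,t)}y)$ is a free action generating $\cT_{\rho,\delta}$.
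\end{proof}

\section{The perturbation theorem}

This section proves Theorem \ref{perturbation}. Let $G$ and $\cR$ be as in its statement, with $\cR$ defined on a probability space $(X,\nu)$. Let $\cA\subset[\cR]^G$ be the set of free actions which generate $\cR$. Being a free action is a closed condition, and generating $\cR$ is a $G_\delta$ condition. So $\cA$ is a Polish space, and it is nonempty by Lemma \ref{nonempty}. The precise statement is the following.

\begin{theorem}\label{generic}
The two-sided SAT actions form a dense $G_\delta$ subset of $\cA$.
\end{theorem}

The first lemma is a variant of the existence of superswitching elements \cite{FHTV19,EK23}.

\begin{lemma}\label{words}
For every finite $F\subset G$, there are $s_1,s_2,\ldots\in G$ such that the expressions
$$f_0s_{j_1}^{\pm1}f_1\cdots s_{j_n}^{\pm1}f_n\qquad(n\ge0,\ f_i\in F,\ j_1,\dots,j_n\text{ distinct})$$
represent pairwise distinct elements of $G$.
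\end{lemma}
\begin{proof}
By induction, it suffices to find, for a finite set $A\subset G$, an element $s$ such that the products $as^{\pm1}b$ with $a,b\in A$ are pairwise distinct and lie outside $A$.

Call a set \emph{small} if it is covered by finitely many cosets of subgroups of infinite index. By Neumann's lemma \cite{Ne54}, $G$ is not small. Finite sets are small. Since $G$ is ICC, so are the sets $\{s\mid s^{\pm1}xs^{\mp1}=y\}$ with $x\ne e$. Hence the unsuitable elements $s$ lie in the union of a small set $\Sigma$ and of finitely many sets $Q_1,\dots,Q_r$ of the form $\{s\mid sxs=y\}$.

If $s$ and $hs$ both lie in $\{s\mid sxs=y\}$, then $(sx)h(sx)^{-1}=h^{-1}$. For $h\ne e$, this confines $s$ to a small set. Suppose that every element of $G$ is unsuitable, and fix distinct $h_0,\dots,h_r\in G$. For each $s$, either some $h_is$ lies in $\Sigma$, or two of them lie in the same $Q_l$. Then $G$ is small, a contradiction.
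\end{proof}

The second lemma extends a coboundary on a finite subrelation to the orbit cocycle of an action.

\begin{lemma}\label{extension}
Let $Z\subset X$ have nonnull complement, let $\cQ$ be a subrelation of $\cR|_Z$, and let $\psi:Z\to G$ be measurable, with finite range and injective on each $\cQ$-class. There is $\beta\in\cA$ such that $\beta_{\psi(x')\psi(x)^{-1}}(x)=x'$ for all $(x',x)\in\cQ$.
\end{lemma}
\begin{proof}
Take $\alpha\in\cA$. By freeness, there is a nonnull set $U$ such that the sets $\alpha_g(U)$, $g\in\psi(Z)$, are disjoint and their union has nonnull complement. Let $x\mapsto\bar x$ select a point in each $\cQ$-class, and let $u_0$ be a partial isomorphism of $\cR$ from the set of selected points onto $U$. Then $u(x)=\alpha_{\psi(x)}(u_0\bar x)$ is a partial isomorphism defined on $Z$. Its domain and range have nonnull complements, so it extends to an element of $[\cR]$. Put $\beta_g=u^{-1}\alpha_gu$.
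\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
For $\zeta_\pm\in\cP(X)$ and $r>0$, consider the set of actions for which some $\kappa\in\Prob(G)$ satisfies $\|\kappa*\nu-\zeta_+\|<r$ and $\|\check\kappa*\nu-\zeta_-\|<r$. This set is open. By Lemma \ref{convex}, the two-sided SAT actions form the intersection of countably many such sets. We show that each of them is dense.

Fix $\alpha\in\cA$, a finite set $E\subset G$ and a small $\eps>0$. We construct $\beta\in\cA$ and $\kappa\in\Prob(G)$ such that $\nu\{\beta_g\ne\alpha_g\}\le6\eps$ for $g\in E$ and, for the action $\beta$,
\begin{equation}\label{goal}
\|\kappa*\nu-\zeta_+\|\le22\eps,\qquad\|\check\kappa*\nu-\zeta_-\|\le22\eps.
\end{equation}

\textbf{Step 1: a tower.} Choose a finite subrelation $\cQ<\cR$ such that, for $x$ outside a set of measure $\eps$, we have $(\alpha_gx,x)\in\cQ$ for all $g\in E$. Put $S(x)=\{f\in G\mid(\alpha_fx,x)\in\cQ\}$. Choose a finite set $F_0\subset G$ and a subset $X_0$ of a transversal of $\cQ$ with two properties:
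\begin{itemize}
\item $S(x)\subset F_0$ for all $x\in X_0$;
\item the $\cQ$-saturation $X'$ of $X_0$ is not conull, but has measure $>1-\eps$ for each of $\nu,\zeta_+,\zeta_-$.
\end{itemize}
The set $F=F_0^{-1}F_0$ is symmetric and contains $F_0$.

The map $(f,x)\mapsto\alpha_fx$ is a bijection from $\{(f,x)\mid x\in X_0,\ f\in S(x)\}$ onto $X'$. As $\cR$ is of type $\III$, it extends to an embedding of $F\times X_0$ in $X$ which sends $(f,x)$ into the class of $x$ and whose range is not conull. We identify $F\times X_0$ with this range. Outside a set of $\nu$-measure $2\eps$, a point is of the form $(f,x)$ with
\begin{equation}\label{tower}
gf\in F_0\quad\text{and}\quad\alpha_g(f,x)=(gf,x)\qquad\text{for all }g\in E.
\end{equation}
Let $\nu'$ and $\zeta'_\pm$ be the normalized restrictions of $\nu$ and $\zeta_\pm$ to $X'\subset F_0\times X_0$. They are within $2\eps$ of $\nu$ and $\zeta_\pm$. Let $\nu_0$ be the marginal of $\nu'$ on $X_0$.

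Apply Lemmas \ref{locally finite} and \ref{convex} to $\cR_0=\cR|_{X_0}$. We obtain a finite subgroup $K<[\cR_0]$ and $b_\pm\in\Prob(F_0\times K)$ such that
\begin{equation}\label{targets}
\Big\|\sum_{f,k}b_\pm(f,k)\,\delta_f\otimes k\nu_0-\zeta'_\pm\Big\|<\eps.
\end{equation}

\textbf{Step 2: inserting words.} Choose integers $M>|K|^2|F|/\eps^2$ and $L>M/\eps$. Take $(s_j)$ from Lemma \ref{words}. For a multiple $N$ of $|K|^2$, let $S=\{s_j^{\pm1}\mid j\le N\}$. Choose $\ell:S\to K$ so that the pairs $(\ell(s_j),\ell(s_j^{-1}))$ are equidistributed in $K\times K$. The alphabet $S\times F$ has $D=2N|F|$ letters. Let $I$ be the set of its words of length $0\le|w|<L$, with weights $p(w)=L^{-1}D^{-|w|}$.

By Proposition \ref{absorption}, we can choose $N>L^2/\eps$ and an isomorphism $\Theta$ of $\cR_0$ onto $\cR_0\times I^2$ such that $\mathrm{id}\times\Theta$ sends $\nu'$ and $\zeta'_\pm$ to within $\eps$ of $\nu'\otimes p$ and $\zeta'_\pm\otimes p$. We now view $F\times X_0\times I$ as a subset of $X$ by means of $\mathrm{id}\times\Theta^{-1}$. Then
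\begin{equation}\label{product}
\|\nu-\nu'\otimes p\|\le3\eps,\qquad\|\zeta_\pm-\zeta'_\pm\otimes p\|\le3\eps.
\end{equation}
Let $I_0\subset I$ consist of the words in which no index $j$ occurs twice. We have $p(I\setminus I_0)\le L^2/N<\eps$.

\textbf{Step 3: the new action.} For $w=(t_1,f_1)\cdots(t_n,f_n)$, put $\bar w=t_1f_1\cdots t_nf_n\in G$ and $\ell(w)=\ell(t_1)\cdots\ell(t_n)\in K$. Declare two points $(f,x,w)$ of $Z=F\times X_0\times I_0$ equivalent if they give the same value of $\ell(w)^{-1}x$. This is a subrelation of $\cR$. By Lemma \ref{words}, the map $\psi(f,x,w)=f\bar w$ is injective on its classes. Let $\beta\in\cA$ be given by Lemma \ref{extension}. Then
\begin{equation}\label{old}
\beta_g(f,x,w)=(gf,x,w)\qquad\text{whenever }gf\in F\text{ and }w\in I_0.
\end{equation}
Since $\nu(X\setminus Z)\le4\eps$, comparison with \eqref{tower} gives $\nu\{\beta_g\ne\alpha_g\}\le6\eps$ for $g\in E$. All convolutions below refer to $\beta$.

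\textbf{Step 4: averaging.} A \emph{string} of length $m$ is an expression $\gamma=t_1f_1\cdots f_{m-1}t_m$ with $t_i\in S$ and $f_i\in F$. Its formal inverse $\gamma^{-1}$ is again a string. Put $\ell(\gamma)=\ell(t_1)\cdots\ell(t_m)$, and call $(\ell(\gamma),\ell(\gamma^{-1}))$ the \emph{label} of $\gamma$. For a uniformly random string, the labels of the successive initial strings are independent and uniform on $K\times K$. Indeed, each new $t_i$ multiplies the two entries by a uniform pair independent of the past.

Fix $k,k'\in K$. Choose $m$ uniformly in $\{1,\dots,M\}$, and then $\gamma$ uniformly among the strings of length $m$ with label $(k,k')$. Let $\kappa_{k,k'}\in\Prob(G)$ be the law of the element represented by $\gamma$. Note that $\check\kappa_{k,k'}=\kappa_{k',k}$. For $f\in F$ and $w\in I$, the concatenation $\gamma fw$ is a word. If it lies in $I_0$, the definition of $\beta$ gives
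\begin{equation}\label{new}
\beta_\gamma(f,x,w)=(e,kx,\gamma fw).
\end{equation}

Let $p_f$ be the law of $\gamma fw$ when $w$ has law $p$ and is independent of $\gamma$. There are $D^m/(|K|^2|F|)$ strings of length $m$ with a given label. So for $M\le|v|<L$,
$$\frac{p_f(v)}{p(v)}=\frac{|K|^2|F|}{M}\sum_{m=1}^M1_{C_m}(v),$$
where $C_m$ is the event that the first $m$ letters of $v$ form a string with label $(k,k')$ followed by $f$. For $v$ uniform of a given length, these events are independent and have probability $1/(|K|^2|F|)$. The ratio above thus has mean $1$ and variance less than $\eps^2$. Both $p$ and $p_f$ give mass $M/L$ to the remaining lengths. Hence $\|p_f-p\|\le3\eps$, and $\gamma fw\in I_0$ with probability at least $1-4\eps$. By \eqref{new}, every $\xi\in\cP(F\times X_0)$ with marginal $\nu_0$ satisfies
\begin{equation}\label{average}
\|\kappa_{k,k'}*(\xi\otimes p)-\delta_e\otimes k\nu_0\otimes p\|\le8\eps+3\eps.
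\end{equation}

Let $f,f'\in F_0$. The measure $\xi=f'^{-1}\nu'$, translated in the first coordinate, lives on $F\times X_0$ and has marginal $\nu_0$. Using \eqref{average} once and \eqref{old} twice, we get
$$\|\delta_f*\kappa_{k,k'}*\delta_{f'^{-1}}*(\nu'\otimes p)-\delta_f\otimes k\nu_0\otimes p\|\le15\eps.$$
Finally, put
$$\kappa=\sum_{f,k,f',k'}b_+(f,k)\,b_-(f',k')\,\delta_f*\kappa_{k,k'}*\delta_{f'^{-1}}.$$
The measure $\check\kappa$ is given by the same formula with $b_+$ and $b_-$ exchanged. Now \eqref{goal} follows from \eqref{targets} and \eqref{product}.
\end{proof}

\section{Poisson boundaries with a prescribed rigid flow}

To obtain Theorem \ref{main}, we still have to attach a random walk to the action. We adapt the construction of Liouville measures by Kaimanovich--Vershik \cite{KV83} and Rosenblatt \cite{Ro81}. Time-dependent analogues are due to Connes--Woods \cite{CW89} and Elliott--Giordano \cite{EG93}.

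Recall that an action is amenable if and only if its orbit relation and almost all its stabilizers are amenable \cite{AEG94}. In that case there are measurable maps $m_n:X\to\Prob(G)$ such that $\int\|hm_n(x)-m_n(hx)\|\,\rd\nu(x)\to0$ for all $h\in G$ \cite{AR00}. In the next two lemmas, $G\curvearrowright(X,\nu)$ is amenable and two-sided SAT.

\begin{lemma}\label{one step}
Let $\xi\in\cP(X)$, let $\Phi\subset\ell^1(G)$ be finite and let $\eps>0$. There is a symmetric $\kappa\in\Prob(G)$ of full support such that $\|\kappa*\xi-\nu\|<3\eps$ and $\|a*\kappa\|<\|a*\nu\|+3\eps$ for all $a\in\Phi$.
\end{lemma}
\begin{proof}
Choose $m=m_n$ such that $\sum_h|a(h)|\int\|hm(x)-m(hx)\|\,\rd\nu(x)<\eps$ for $a\in\Phi$. Put $\tau_g=g^{-1}\big(m(\cdot)(g)\,\nu\big)$, so that $\sum_gg\tau_g=\nu$. The measure $g\tau_{h^{-1}g}$ has density $x\mapsto m(h^{-1}x)(h^{-1}g)$ with respect to $h\nu$. Replacing this density by $m(x)(g)$ shows that
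\begin{equation}\label{amenable}
\sum_g\Big\|\sum_ha(h)\tau_{h^{-1}g}\Big\|<\|a*\nu\|+\eps\qquad(a\in\Phi).
\end{equation}
Let $(A_i)$ be a finite partition of $X$ into nonnull sets, let $\nu_i$ be the normalized restriction of $\nu$ to $A_i$, and put $p_i(g)=\tau_g(A_i)$. By martingale convergence, we can choose the partition so that $\sum_g\|\tau_g-\sum_ip_i(g)\nu_i\|<\eps$. Using \eqref{amenable}, we then have
$$\sum_i\|p_i\|=1,\qquad\Big\|\sum_ip_i*\nu_i-\nu\Big\|<\eps,\qquad\sum_i\|a*p_i\|<\|a*\nu\|+\eps.$$
Lemma \ref{convex} provides $\kappa_{ij}\in\Prob(G)$ with
$$\big\|\kappa_{ij}*\check p_j*\xi-\|p_j\|\nu_i\big\|\le\eps\|p_j\|,\qquad\big\|\check\kappa_{ij}*\check p_i*\xi-\|p_i\|\nu_j\big\|\le\eps\|p_i\|.$$
The probability measure $\kappa'=\sum_{i,j}p_i*\kappa_{ij}*\check p_j$ satisfies $\|\kappa'*\xi-\nu\|<2\eps$ and $\|a*\kappa'\|\le\sum_i\|a*p_i\|$, and so does $\check\kappa'$. We take the average of $\kappa'$ and $\check\kappa'$, and mix it with a small multiple of a symmetric measure of full support.
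\end{proof}

\begin{lemma}\label{walk}
There are a symmetric $\mu\in\Prob(G)$ of full support and a probability measure $\nu_\infty\sim\nu$ such that $(X,\nu_\infty)$ is the Poisson boundary of $\mu$.
\end{lemma}
\begin{proof}
Let $(a_i)$ be dense in $\ell^1(G)$. We construct $\mu=\sum_{k\ge1}2^{-k}\mu_k$ by induction. Given $\mu_1,\dots,\mu_{k-1}$, put
$$\mu_{<k}=\sum_{j<k}2^{-j}\mu_j,\qquad\gamma_k=2^{1-k}\sum_{n\ge0}\mu_{<k}^{*n}\in\Prob(G),\qquad\nu_k=\gamma_k*\nu.$$
Lemma \ref{one step} gives a symmetric $\mu_k$ of full support such that
\begin{equation}\label{induction}
\|\mu_k*\nu_k-\nu\|<2^{-k},\qquad\|a_i*\gamma_j*\mu_k\|<\|a_i*\nu_j\|+2^{-k}\quad(i,j\le k).
\end{equation}

Sorting the terms of $\gamma_{k+1}$ by the number of factors $\mu_k$, we find
$$\nu_{k+1}=\sum_{n\ge0}2^{-n-1}(\gamma_k*\mu_k)^{*n}*\nu_k.$$
Since $\|\gamma_k*\mu_k*\nu_k-\nu_k\|<2^{-k}$, it follows that $\|\nu_{k+1}-\nu_k\|\le2^{-k}$. Let $\nu_\infty\in\cP(X)$ be the limit of $(\nu_k)$. The identity $\nu_k-\mu_{<k}*\nu_k=2^{1-k}\nu$ shows that $\mu*\nu_\infty=\nu_\infty$. So $\nu_\infty$ is quasi-invariant. A two-sided SAT action is ergodic, hence $\nu_\infty\sim\nu$. The SAT property also makes the Poisson transform of $\nu_\infty$ isometric.

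Let $f$ be a bounded $\mu$-harmonic function, so that $\langle b*(\delta_e-\mu),f\rangle=0$ for all $b\in\ell^1(G)$. With $\mu_{\ge j}=\sum_{k\ge j}2^{j-1-k}\mu_k\in\Prob(G)$, we have
$$\gamma_j*(\delta_e-\mu)=2^{1-j}(\delta_e-\gamma_j*\mu_{\ge j}).$$
For $j\ge i$, we deduce from \eqref{induction} that
$$|\langle a_i,f\rangle|=|\langle a_i*\gamma_j*\mu_{\ge j},f\rangle|\le\|f\|_\infty\big(\|a_i*\nu_j\|+2^{-j}\big).$$
Thus $|\langle a,f\rangle|\le\|f\|_\infty\|a*\nu_\infty\|$ for all $a\in\ell^1(G)$. By the Hahn--Banach theorem, $f$ is the Poisson transform of an element of $\rL^\infty(X)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $N$ be the hyper-FC-centre of $G$. It is an amenable normal subgroup, and it is trivial if $G$ is ICC. Since $G$ is not Choquet--Deny, $G/N$ is an infinite ICC group (see \cite{FHTV19,EK23}). Theorem \ref{model} gives an amenable ergodic relation $\cR$ with Krieger flow $\theta$. By Theorem \ref{perturbation}, it is generated by a free two-sided SAT action of $G/N$. As an action of $G$, this action is amenable and two-sided SAT. We conclude by Lemma \ref{walk}.
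\end{proof}

\section{A boundary of type $\III_0$ with finite entropy}

We now prove Theorem \ref{entropy}. The group is a lamplighter group with infinitely many tapes. On each tape, the walk randomizes everything except one finite window. The probability of what is left in the $k$-th window is arranged to cancel, modulo a large power of $2$, the exponent of the contraction that took place while the window was written.

\subsection{The group}

For $k\ge1$, let $q_k$ be the largest power of $2$ not exceeding $k$. For $c\in\Z/q_k\Z$, define $d_k(c)\in\{0,\dots,q_k-1\}$ by
$$d_k(c)\equiv c+1+\log_2q_k\pmod{q_k}.$$
Let $C_k=\{(c,l)\mid c\in\Z/q_k\Z,\ 1\le l\le d_k(c)\}$, so that $2|C_k|=q_k(q_k-1)$. Put
$$S_k=\Z/(k+1)\Z\times\Z/q_k\Z\times(C_k\sqcup\{*\}).$$
\emph{Tape} $k$ is $Y_k=\Z\times S_k$, and its $n$-th \emph{slot} is $\{n\}\times S_k$. Tape $0$ is $Y_0=\Z$, and its slots are single points.

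Let $\Lambda=\bigoplus_{k\ge0}\Z\be_k$, with coordinates $r_k$. Consider the homomorphisms
$$n_0=r_0,\qquad n_k=r_{k+1}\quad(k\ge1),\qquad\chi=n_0+\sum_{k\ge1}|S_k|\,n_k.$$
An element $z\in\Lambda$ acts on $Y_0$ by adding $n_0(z)$, and on $Y_k$ by
$$z\cdot(n,i,y,\omega)=(n+n_k(z),\ i+r_k(z),\ y+\chi(z),\ \omega).$$
A translation of the coordinate $y$ will be called a \emph{rotation}. With $Y=\bigsqcup_kY_k$, our group is
$$G=\Big(\bigoplus_Y\Z/2\Z\Big)\rtimes\Lambda.$$
We regard $r_k$, $n_k$ and $\chi$ as homomorphisms on $G$. For $j\ge1$, let $G_j$ be the subgroup of all $(f,z)$ such that $f|_{Y_k}=0$ and $r_k(z)=0$ for $k\ge j$. These subgroups increase to $G$.

Let $X_k$ be the locally compact group of configurations $Y_k\to\Z/2\Z$ which vanish on all sufficiently negative slots. Let $O_k$ be the compact open subgroup of those supported on the slots $n\ge1$, and let $h_k$ be the Haar measure with $h_k(O_k)=1$. The group $G$ acts on $X=\prod_{k\ge0}X_k$ by $(f,z)x=f+zx$.

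\subsection{The model action}

Fix $k\ge1$. A \emph{stamp} at $(i,y)$ is the following random configuration on slot $0$ of tape $k$:
\begin{itemize}
\item it equals $1$ at $(0,i,y,*)$;
\item it has independent fair bits at the sites $(0,i,y,(c,l))$ and $(0,i+1,y+c,(c,l))$, for $(c,l)\in C_k$;
\item it vanishes elsewhere.
\end{itemize}
A \emph{pattern} is a possible value $p$ of a sum of independent stamps at $(0,y_0),\dots,(N-1,y_{N-1})$, where $1\le N\le k$. The sites marked $*$ determine $N$ and the $y_i$. We put $s(p)=y_0$ and $t(p)=y_{N-1}$.

Only consecutive stamps can overlap, and they share $d_k(y_i-y_{i-1})$ sites. Suppose that $y_0$ is given, that $N$ has law $2^{-N}$ on $\{1,2,\dots\}$ conditioned on $N\le k$, and that $y_1,y_2,\dots$ are independent and uniform. Then the probability of a pattern $p$ with $s(p)=y_0$ is a constant multiple of $2^{-W_k(p)}$, where
$$W_k(p)=\sum_{i=1}^{N-1}\big(1+\log_2q_k+2|C_k|-d_k(y_i-y_{i-1})\big)\in\Z.$$
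The function $W_k$ is rotation invariant. By the choice of $d_k$,
\begin{equation}\label{congruence}
W_k(p)\equiv s(p)-t(p)\pmod{q_k}.
\end{equation}
If $x_k\in p+O_k$ for a pattern $p$, we write $s(x_k)$, $t(x_k)$, $W_k(x)$ for the values at $p$. Otherwise we put $W_k(x)=0$. We also put $W_0=0$.

For $j\ge1$, let $\eta_j$ be the law of the following Markov chain $(x_k)_{k\ge j}$:
\begin{itemize}
\item $s(x_j)$ is uniform;
\item given $s(x_k)$, a pattern $p$ is drawn as above, and $x_k$ is uniform in $p+O_k$;
\item $s(x_{k+1})$ is uniform among the lifts of $t(x_k)$ to $\Z/q_{k+1}\Z$.
\end{itemize}
The measure $m_j=h_0\otimes\dots\otimes h_{j-1}\otimes\eta_j$ is carried by the set $E_j$ of all $x$ such that, for every $k\ge j$, $x_k$ is a pattern modulo $O_k$ and $s(x_{k+1})\equiv t(x_k)\pmod{q_k}$. By rotation invariance, $\eta_{j+1}$ is a marginal of $\eta_j$, and
$$m_j=c_j\,2^{-W_j}\,1_{E_j}\,m_{j+1}$$
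for a constant $c_j>0$. Hence the measures $\big(\prod_{1\le k<j}c_k2^{-W_k}\big)m_j$ are the restrictions to $E_j$ of a single $\sigma$-finite measure $m$ on $\bigcup_jE_j$.

An element $g\in G_j$ acts on the tapes $k\ge j$ as the rotation by $\chi(g)$, which preserves $\eta_j$. It multiplies the Haar measure of subsets of $\prod_{k<j}X_k$ by $2^{-\chi(g)}$. Therefore $m$ is quasi-invariant under $G$, and
$$\frac{\rd m(gx)}{\rd m(x)}=2^{-\delta(g,x)},\qquad\delta(g,x)=\chi(g)+\sum_k\big(W_k(gx)-W_k(x)\big).$$
For each $g$, only finitely many terms of this sum are nonzero.

\begin{proposition}\label{solenoid}
The action $G\curvearrowright(X,m)$ is ergodic. Its Krieger flow is the suspension of the dyadic odometer under the constant ceiling $\log2$.
\end{proposition}
\begin{proof}
By \eqref{congruence}, the residues $s(x_k)+\sum_{i<k}W_i(x)\in\Z/q_k\Z$ are compatible for large $k$. They define a dyadic integer $\varphi(x)\in\Z_2$, and $\varphi(gx)=\varphi(x)+\delta(g,x)$. Let $G$ act on $X\times\Z$ by $g(x,n)=(gx,n+\delta(g,x))$. The function $\varphi(x)-n$ is invariant. We claim that every bounded invariant function $F$ is a function of $\varphi(x)-n$.

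Fix $j$. On $E_j$, put $b_j=\sum_{k<j}W_k$ and $\varphi_j=\varphi-b_j$. For $k\ge j$, let $u_k$ be $x_k$ rotated by $-s(x_k)$. The sequence $(x_k)_{k\ge j}$ corresponds bijectively to $(\varphi_j,(u_k)_{k\ge j})$. Under $\eta_j$, these new variables are independent and $\varphi_j$ is Haar distributed. In the coordinates
$$\big((x_k)_{k<j},\ (u_k)_{k\ge j},\ \varphi_j,\ n-b_j\big)$$
on $E_j\times\Z$, an element $g\in G_j$ fixes the second entry and adds $\chi(g)$ to the last two.

The lamps in $G_j$ form a dense subgroup of $\prod_{k<j}X_k$, so $F$ does not depend on the first entry. By invariance under $\be_0$, it is then a function of $(u_k)_{k\ge j}$ and of $\varphi_j-(n-b_j)=\varphi-n$. The same holds for every larger $j$. By Kolmogorov's zero-one law, $F$ is a function of $\varphi-n$ alone on each $E_j\times\Z$. This proves the claim.

The Mackey range of $\delta$ is thus the translation action $\Z\curvearrowright\Z_2$, which is ergodic. The Krieger flow is induced from it along $2^\Z<\R^*_+$.
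\end{proof}

\subsection{The random walk}

A \emph{regular step of level} $j\ge1$ is the following random element $(f,z)$ of $G$. We draw $U$ uniformly from $\{1,\dots,q_j\}$ and put $z=U\be_0+\be_1+\dots+\be_j$. The configuration $f$ is the sum of the following terms, with independent bits:
\begin{itemize}
\item fair bits on the slots $1,\dots,U$ of tape $0$;
\item fair bits on the whole slot $1$ of tape $k$, for $1\le k<j$;
\item a stamp at $(0,U)$ on tape $k$, for $1\le k\le j$.
\end{itemize}
An \emph{exceptional step of level} $j\ge0$ is uniform on the finite set formed by $-\be_j$ and the single lamps in slot $0$ of tape $j$. Let $\mu$ be the law of a step which is regular of level $j$ with probability $\frac{11}{12}2^{-j}$, and exceptional of level $j$ with probability $4^{-j-2}$.

A step of level $j$ takes $\exp(O(j^5))$ values, so $H(\mu)<\infty$. The semigroup generated by the support of $\mu$ projects onto $\Lambda$. Since the lamps are torsion, it is a group. It contains a lamp in each $\Lambda$-orbit of $Y$, and so equals $G$. Thus $\mu$ is nondegenerate.

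Write $w_n=(f_n,z_n)$ for the random walk. Each $n_k(w_n)$ has positive drift, so $f_n$ converges pointwise to a random point $x\in X$. This point depends equivariantly on the steps. Let $\nu$ be its law.

\begin{lemma}\label{class}
The measures $\nu$ and $m$ are equivalent.
\end{lemma}
\begin{proof}
Let $\sigma_k$ be the time of the first regular step of level $\ge k$. Let $N_k$ be the number of regular steps of level $\ge k$ in $[\sigma_k,\sigma_{k+1}]$. A regular step of level $\ge k$ has level $>k$ with probability $1/2$. So the $N_k$ are independent, with law $2^{-N}$.

To a regular step of level $j$ at time $n$, attach the residue $\chi(w_{n-1})+U\in\Z/q_j\Z$. Given the kinds and levels of all steps, these residues are independent and uniform. Let $y_0,\dots,y_{N_k-1}$ be the residues modulo $q_k$ of the $N_k$ steps above. Let $\hat p_k$ be the sum of their stamps on tape $k$, placed at the points $(i,y_i)$. The last step used for $\hat p_k$ is the first one used for $\hat p_{k+1}$. So, conditionally on $N_k\le k$ for all $k\ge j$, the sequence $(\hat p_k)_{k\ge j}$ has the law of the patterns under $\eta_j$.

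Say that $k$ is \emph{bad} if one of the following happens:
\begin{itemize}
\item $N_k>k$;
\item an exceptional step of level $\ge k$ occurs before $\sigma_{k+1}$;
\item after $\sigma_{k+1}$, the walk $n_k(w_n)$ goes below its value at that time.
\end{itemize}
Each of these events has probability at most $2^{-k}$, the last one by the gambler's ruin formula. So almost surely only finitely many $k$ are bad. If $k$ is not bad, then $x_k\in\hat p_k+O_k$.

Every slot $n\ge1$ of every tape $k$ receives fresh fair bits at the step where $n_k$ first reaches or exceeds $n$. Conditionally on all other choices, the positive slots of $x$ are thus uniformly distributed in $\prod_kO_k$.

Consider the law of $x$ on the event that no $k\ge j$ is bad. It is invariant under $\prod_kO_k$, and its projection to $\prod_{k\ge j}X_k/O_k$ is absolutely continuous with respect to that of $\eta_j$. As $\prod_{k<j}X_k/O_k$ is countable, this law is absolutely continuous with respect to $m_j$. Hence $\nu\ll m$. Since $\nu$ is stationary, it is quasi-invariant, and the ergodicity of $m$ gives $\nu\sim m$.
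\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
By Proposition \ref{solenoid} and Lemma \ref{class}, it suffices to verify the hypothesis of Theorem \ref{criterion}. Fix $\eps>0$ and a large $J$.

For each time $i\le n$, record a blank if the step has level $<J$. If it has level $j\ge J$, record the step together with $\chi(w_{i-1})$ modulo $q_j$. The entropy of one step, censored in this way, tends to $0$ as $J\to\infty$. So does the expectation of $1_{j\ge J}\log q_j$. Choose $J$ large enough. By the law of large numbers, the record then lies in a fixed set of at most $\exp(\eps n/2)$ elements, with probability tending to $1$.

The record determines $f_n$ on all tapes $k\ge J$, as well as $r_k(z_n)$ for $k\ge J$. With probability tending to $1$, the other coordinates of $z_n$ lie in a fixed set of $O(n^J)$ elements.

Let $k<J$. We have $x=w_nx'$, where $x'$ has law $\nu$, and so
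$$z_n^{-1}f_n=z_n^{-1}x-x'.$$
On the slots $\le0$ of tape $k$, the left side is determined by $x$, $z_n$ and the class of $x'_k$ in the countable set $X_k/O_k$. The law of this class does not depend on $n$. On the positive slots, the left side vanishes beyond slot $\max_{i\le n}n_k(w_i)-n_k(w_n)$. By time reversal, this number has the law of $-\min_{i\le n}n_k(w_i)$, which is tight because the drift is positive.

Hence, outside an event of probability $1/4$, the restriction of $f_n$ to the tapes $k<J$ lies in a set which depends only on $(x,z_n)$ and has bounded size. Altogether, for large $n$, the element $w_n$ lies with probability at least $1/2$ in a set $A_n(x)$ of size at most $\exp(\eps n)$.
\end{proof}

\begin{question*}
Can the Poisson boundary of a nondegenerate measure be of type $\III_0$ when the measure is finitely supported, or when it is symmetric and of finite entropy?
\end{question*}

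\section{Poisson boundaries of free groups}

We finish with Theorem \ref{free}. Let $G$ be a free group of finite rank at least two, and let $(B,\nu)$ be the Poisson boundary of a nondegenerate measure $\mu$. There is an equivariant map $b:B\to\partial G$, and $m=b_*\nu$ is nonatomic \cite{Wo89}. It has full support by minimality.

Let $w\in G$ and $y\in B$ be independent, with laws $\mu^{*n}$ and $\nu$. Then $x=wy$ has law $\nu$. Put
$$a_n=-\log\mu^{*n}(w),\qquad s_n=\log\frac{\rd(w\nu)}{\rd\nu}(x).$$
The conditional probability of the value $w$, given $x$, is $\exp(s_n-a_n)$. In particular $s_n\le a_n$. Since $G$ is nonamenable, $a_n$ and $|w|$ tend to infinity in probability.

\begin{lemma}\label{distortion}
We have $s_n/a_n\to1$ in probability.
\end{lemma}
\begin{proof}
Fix $\eps>0$, and choose $r$ such that all cylinders of length $r$ have $m$-measure $<\eps$. Constants $C_i$ depend on $\eps$ but not on $n$. Call $j\ge0$ a \emph{drop} of $\xi\in\partial G$ if the cylinder of length $j+2r$ around $\xi$ has less than half the measure of the one of length $j$.

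Condition on $w$, with $|w|>r$, and let $V$ be the cylinder given by the first $|w|-r$ letters of $w$. The point $\xi=b(x)=wb(y)$ lies in $V$ with probability at least $1-\eps$. At most two cylinders $V'\subset V$ of length $|w|+r$ have $m(V')\ge m(V)/2$. For each of them, $w^{-1}V'$ is a cylinder of length $\ge r$. So with probability at least $1-3\eps$, we have $\xi\in V$ and $|w|-r$ is a drop of $\xi$, say the $N$-th one. In that case $m(V)\le2^{-\lfloor(N-1)/2r\rfloor}$.

Still given $w$, the event that $\xi\in V$ and $\exp(s_n)\le\eps/m(V)$ has probability at most $\eps$. Outside this event as well, we get $N\le C_1(a_n+1)$.

Now condition on $x$. For each $N$, at most $C_2$ elements $w$ correspond to the $N$-th drop of $\xi$ as above. Those which have conditional probability at most $\eps/(2C_2N^2)$ have total probability at most $\eps$, after summing over $N$. Hence
$$0\le a_n-s_n\le2\log(a_n+1)+C_3$$
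with probability at least $1-5\eps-o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{free}]
Let $N_k=2^{10^k}$. On $I_k=\{0,\dots,N_k\}$, give mass $1/2$ to $0$ and mass $1/(2N_k)$ to every other point. The tail relation $\cR$ on $\prod_{k\ge1}I_k$, with the product measure $\zeta$, is amenable and ergodic. It is of type $\III$ by Moore's criterion \cite{Mo67}, since the logarithm of the $k$-th weight takes two distant values with probability $1/2$ each.

Suppose that $B$ has the same Krieger flow. We may then identify its orbit relation with $\cR$, so that $\nu\sim\zeta$. Replacing $\nu$ by $\zeta$ in the derivative defining $s_n$ gives
$$s'_n=\log2\sum_k10^k\big(1_{x_k\ne0}-1_{y_k\ne0}\big).$$
The difference $s_n-s'_n$ is tight, because $x$ and $y$ both have law $\nu$. By Lemma \ref{distortion}, we have $a_n/2\le s'_n\le2a_n$ with probability tending to $1$.

On this event, let $k$ be the largest index of a nonzero term in $s'_n$. Then $y_k=0$, and $s'_n/(10^k\log2)$ lies in $[8/9,10/9]$. So $k$ is determined by $a_n$ and tends to infinity with it. But $a_n$ is independent of $y$, and $\nu\{y_k=0\}\to1/2$ as $k\to\infty$, since $\nu\ll\zeta$. The event thus has probability at most $1/2+o(1)$, a contradiction.
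\end{proof}

\end{document}
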